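\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb{R}}
\def\p{\partial}
\def\div{{\rm div\,}}
\def\bu{{\bf u}}
\def\bV{{\bf V}}
\def\be{{\bf e}}

\begin{document}

\title[Steady viscous flows singular on a wall]{The steady viscous self-similar flows in a half-space and their singularities on the wall}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study steady Navier--Stokes flows in a half-space with the no-slip condition and no external force. In every dimension $n\geq 8$ we construct a flow, homogeneous of degree $-1$, which has locally finite Dirichlet energy, satisfies the local energy equality up to the wall and is smooth at every interior point, but which is unbounded along an $(n-7)$-dimensional subspace of the wall. Hence a suitable weak solution need not be regular up to a flat boundary, even if it is smooth inside. In particular, the finite-energy self-similar boundary singularities asked about by \v{S}ver\'ak do exist in these dimensions, provided the singular set is not required to be a single point. The profile of the flow depends on one polar angle and solves a system of ordinary differential equations with critical Sobolev growth. Compactness is recovered from the sign of the polar velocity and from a Lyapunov function for the rescaled system.
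\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the behavior at a rigid wall of steady viscous incompressible flows in the half-space $\R^n_+=\{x_1>0\}$. With unit viscosity and no external force, the velocity $\bu$ and the pressure $p$ satisfy
\begin{align}\label{ns}
\begin{cases}
-\Delta\bu+(\bu\cdot\nabla)\bu+\nabla p=0, &\text{in }\R^n_+,\\
\div\bu=0, &\text{in }\R^n_+,\\
\bu=0, &\text{on }\p\R^n_+.
\end{cases}
\end{align}
A solution is called self-similar if $\bu$ and $p$ are homogeneous of degrees $-1$ and $-2$.

For $n\geq 8$ we split the variables as $x=(x',z,x'')$, with $x'\in\R^7$, $z=x_8$ and $x''\in\R^{n-8}$. In the first group we use the spherical coordinates
\begin{align*}
\rho=|x'|,\qquad \theta=\arccos\frac{x_1}{\rho}\in I:=\Big[0,\frac\pi2\Big],
\end{align*}
with unit vectors $\be_\rho$ and $\be_\theta$. The wall is $\{x_1=0\}$, and it contains the subspace $\Sigma=\{x'=0\}$. We look for flows of the form
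\begin{align}\label{ansatz}
\bu=\frac{a(\theta)\be_\rho+b(\theta)\be_\theta}{\rho}-\frac{z\,h(\theta)}{\rho^2}\,\be_8,\qquad
p=\frac{1}{\rho^2}\Big(\frac c2-3a+h-\frac{b^2}{2}\Big),
\end{align}
where $c$ is a constant. As will be checked in Section \ref{sec2}, the differential equations in \eqref{ns} hold if
\begin{align}\label{ode}
\begin{cases}
-a''-5\cot\theta\,a'+ba'+6a=a^2+c,\\
-h''-5\cot\theta\,h'+bh'+6h=h^2+2ah,\\
b'+5\cot\theta\,b=h-5a.
\end{cases}
\end{align}

Self-similar steady flows go back to Jeffery and Hamel \cite{ha17,je15} in the plane and to Landau \cite{la44} in space. Tian and Xin \cite{tx98}, under axial symmetry, and \v{S}ver\'ak \cite{sv11}, in general, proved that Landau's flows are the only nonzero smooth ones in $\R^3\setminus\{0\}$. For $n\geq4$ there is no nonzero smooth one in $\R^n\setminus\{0\}$; see \cite[Theorem 3]{sv11} and the references there, and \cite{bglwx} for an extension to all flows with $|\bu|\leq C/|x|$. Three-dimensional self-similar flows with singular rays were studied by Li, Li and Yan \cite{lly18}, and flows driven by large homogeneous forces in high dimensions by Gui, Liu, Wang and Xie \cite{glwx26}. In the introduction of \cite{sv11}, \v{S}ver\'ak asked whether \eqref{ns} has a nonzero self-similar solution. He pointed out that in dimension five such a flow would be a boundary singularity of finite energy, and the same is true in higher dimensions. Kang, Miura and Tsai \cite{kmt18} excluded smooth axisymmetric solutions when $n=3$. Forced flows in that class were recently constructed in \cite{wxz26}.

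The background of \v{S}ver\'ak's question is the regularity theory for solutions with finite Dirichlet energy. For smooth data they are smooth when $n\leq 4$ \cite{ge79}. For $n\geq5$, the maximum principle for the head pressure $p+\frac12|\bu|^2$ has been used to construct regular solutions in the whole space by Struwe \cite{st95}, Li and Yang \cite{ly22}, and Wang and Yang \cite{wy26}. In bounded domains of dimension five and six, Frehse and R\r{u}\v{z}i\v{c}ka \cite{fr94,fr96} obtained in this way solutions which are regular in the interior. The method does not reach a no-slip boundary, where the head pressure is not prescribed. What is known there is partial regularity of suitable weak solutions. The interior results of Struwe \cite{st88} for $n=5$ and of Dong and Strain \cite{ds12} for $n=6$ were extended to the boundary by Kang \cite{ka04}, Dong and Gu \cite{dg14}, and Liu and Wang \cite{lw18}. In the opposite direction, Luo \cite{lu19} built irregular steady solutions on tori by convex integration, but these lie outside the energy class. We know of no earlier example, in any dimension, of an unforced steady flow of finite energy which is smooth in the interior and singular on a flat no-slip wall.

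Here we show that such flows exist for every $n\geq8$. They have the form \eqref{ansatz}, and their singular set is exactly $\Sigma$. For $n=8$ this is a straight line in the wall. Along $\Sigma$ the fluid moves toward $z=0$, and it is expelled in the transverse directions. The precise statement is Theorem \ref{main}. It answers the question of local boundary regularity in the negative for $n\geq 8$. It does not decide \v{S}ver\'ak's question for flows whose only singular point is the origin.

Exact solutions that are linear in some of the coordinates form a classical family \cite{li58}. The closest precedent for \eqref{ansatz} is the work of Stow, Duck and Hewitt \cite{sdh01}, who added a velocity along the edge to the Jeffery--Hamel flows in a three-dimensional wedge. Such flows have infinite energy near the edge. Since $|\nabla\bu|$ is of size $|z|\rho^{-3}$, finite energy requires at least seven transverse variables. With seven variables, however, the term $h^2$ in \eqref{ode} has exactly the critical Sobolev growth on $\mathbb S^6$. Standard compactness arguments then fail, and $h$ might concentrate at the pole $\theta=0$.

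We use the fixed point index in a cone \cite{am76,fln82} together with a rescaling argument in the manner of Gidas and Spruck \cite{gs81}. Two properties of \eqref{ode} rule out concentration. First, the quotient $h/a$ is monotone, which forces $b\geq0$, so that the polar velocity points toward the wall. Second, the rescaled equation keeps the drift that $h$ generates through the continuity equation. This drift destroys the usual bubble, as we show by an explicit Lyapunov function.

The rest of the paper has three sections. Section \ref{sec2} states the main results and passes from the profile to the flow. In Section \ref{sec3} we write \eqref{ode} as a fixed point problem and derive the a priori estimates. The profile is constructed in Section \ref{sec4}.

\section{The self-similar flows to the steady Navier--Stokes system with singularities on a flat wall}\label{sec2}

\subsection{The boundary regularity problem}

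Let $B_R^+=\{x\in\R^n_+:|x|<R\}$. As in the boundary regularity theory \cite{ka04,lw18}, we call $(\bu,p)$ a \emph{suitable weak solution} of \eqref{ns} if the following conditions hold. For every $R>0$, one has $\bu\in H^1(B_R^+)\cap L^3(B_R^+)$ and $p\in W^{1,3/2}(B_R^+)$. The equations hold in the sense of distributions, and $\bu$ has zero trace on the wall. Finally,
\begin{align}\label{lei}
2\int_{\R^n_+}|\nabla\bu|^2\phi\,dx\leq\int_{\R^n_+}\Big(|\bu|^2\Delta\phi+(|\bu|^2+2p)\,\bu\cdot\nabla\phi\Big)dx
\end{align}
for all nonnegative $\phi\in C_c^\infty(\R^n)$. The function $\phi$ need not vanish on the wall.

\medskip
{\bf Problem I.} Decide whether a suitable weak solution of \eqref{ns} which is smooth in $\R^n_+$ must be locally bounded up to the wall, and whether a self-similar one must vanish.
\medskip

Both answers are negative in high dimensions.

\begin{theorem}\label{main}
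Let $n\geq8$. There exists a self-similar suitable weak solution $(\bu,p)$ of \eqref{ns} with the following properties.
\begin{enumerate}[(1)]
\item $(\bu,p)$ is smooth in $\overline{\R^n_+}\setminus\Sigma$. In particular it is a classical solution in $\R^n_+$, and $\bu=0$ pointwise on $\p\R^n_+\setminus\Sigma$.
\item For every $R>0$,
\begin{align*}
&\bu,\ p\in L^q(B_R^+)\ \ \text{for } q<\tfrac72,\qquad \nabla\bu,\ \nabla p\in L^q(B_R^+)\ \ \text{for } q<\tfrac73,\\
&\nabla^2\bu\in L^q(B_R^+)\ \ \text{for } q<\tfrac74.
\end{align*}
Moreover, \eqref{lei} holds with equality.
\item $\bu$ is unbounded in every neighborhood of every point of $\Sigma$.
\end{enumerate}
\end{theorem}

\begin{remark}
By homogeneity, the scaled energy $R^{4-n}\int_{B_R^+}|\nabla\bu|^2dx$ is a finite constant independent of $R$. On the wall the head pressure equals $c/(2\rho^2)$, and $c>0$ by Theorem \ref{profile} below. Thus the boundary values that the maximum principle for the head pressure would need are indeed unbounded from above.
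\end{remark}

\begin{remark}
We have no result on Problem I for $n=5,6,7$, nor on self-similar flows that are smooth in $\overline{\R^n_+}\setminus\{0\}$. Also, Theorem \ref{main} is a statement about local regularity. It does not exclude that the Dirichlet problem in a smooth bounded domain with smooth data always has some regular solution.
\end{remark}

\subsection{The reduction to the polar angle}

We supplement \eqref{ode} with the conditions of regularity at the pole and of no slip on the wall:
\begin{align}\label{bc}
a'(0)=h'(0)=b(0)=0,\qquad a\Big(\frac\pi2\Big)=h\Big(\frac\pi2\Big)=b\Big(\frac\pi2\Big)=0.
\end{align}

{\bf Problem II.} Find a constant $c$ and nontrivial functions $a,h\in C^1(I)\cap C^2((0,\frac\pi2])$ and $b\in C^1(I)$ which satisfy \eqref{ode} in $(0,\frac\pi2]$ and \eqref{bc}.

\begin{theorem}\label{profile}
Problem II has a solution such that $0<c\leq36$ and $b\geq0$, while $a$ and $h$ are positive and nonincreasing on $[0,\frac\pi2)$.
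\end{theorem}

This theorem is proved in Sections \ref{sec3} and \ref{sec4}. We first deduce Theorem \ref{main} from it.

\begin{proof}[Proof of Theorem \ref{main}]
Take the solution of Theorem \ref{profile} and define $(\bu,p)$ by \eqref{ansatz}.

{\it Step 1. Smoothness.} Put $\Theta(\theta)=\int_0^\theta b$, and regard $a,h,\Theta$ as functions on the closed hemisphere of $\mathbb S^6$. By \eqref{bc} they are of class $C^1$. Away from the pole, \eqref{ode} reads
\begin{align*}
-\Delta_S a+\nabla_S\Theta\cdot\nabla_S a&=a^2-6a+c,\\
-\Delta_S h+\nabla_S\Theta\cdot\nabla_S h&=h^2+2ah-6h,\qquad \Delta_S\Theta=h-5a.
\end{align*}
The gradients are bounded, so these equations also hold across the pole in the sense of distributions. Interior elliptic regularity shows that $a,h,\Theta$ are smooth near the pole. On $(0,\frac\pi2]$ they are smooth because \eqref{ode} is a regular system there.

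Extend the three functions homogeneously with degree zero in $x'$, and let $\ell=\log\rho$. Then
\begin{align*}
\bu=\bV-z\eta\,\be_8,\qquad \bV=\nabla\Theta+a\nabla\ell,\qquad \eta=\rho^{-2}h,
\end{align*}
and $b^2=|\nabla_S\Theta|^2$. Hence $(\bu,p)$ is smooth in $\overline{\R^n_+}\setminus\Sigma$. By \eqref{bc}, $\bu$ vanishes on $\p\R^n_+\setminus\Sigma$.

{\it Step 2. The equations.} In $\R^7$ we have $\Delta\ell=5\rho^{-2}$. Therefore
\begin{align*}
\div\bV=\rho^{-2}(b'+5\cot\theta\,b+5a)=\eta,
\end{align*}
and so $\div\bu=0$. Next,
\begin{align*}
\p_jV_i-\p_iV_j=\p_ja\,\p_i\ell-\p_ia\,\p_j\ell.
\end{align*}
Since $a$ is homogeneous of degree zero, $(\nabla a\cdot\nabla)\nabla\ell=\rho^{-2}\nabla a$ and $(\nabla\ell\cdot\nabla)\nabla a=-\rho^{-2}\nabla a$. Applying $\p_j$ to the previous identity, or multiplying it by $V_j$, and summing over $j$, we get
\begin{align*}
\Delta\bV-\nabla\div\bV&=\Delta a\,\nabla\ell-3\rho^{-2}\nabla a,\\
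(\bV\cdot\nabla)\bV-\tfrac12\nabla|\bV|^2&=(\bV\cdot\nabla a)\nabla\ell-a\rho^{-2}\nabla a.
\end{align*}
The pressure in \eqref{ansatz} satisfies
\begin{align*}
p+\tfrac12|\bV|^2-\div\bV=\frac{a^2-6a+c}{2\rho^2}.
\end{align*}
The gradient of the right side is $\rho^{-2}\big((a-3)\nabla a-(a^2-6a+c)\nabla\ell\big)$. Thus the terms parallel to $\nabla a$ cancel, and
\begin{align*}
-\Delta\bV+(\bV\cdot\nabla)\bV+\nabla p
=\rho^{-2}\big(-a''-5\cot\theta\,a'+ba'+6a-a^2-c\big)\nabla\ell=0.
\end{align*}
As $\bV$ does not depend on $z$ or $x''$, these are the first seven momentum equations. For the eighth, $\p_zp=0$ and
\begin{align*}
-\Delta u_8+\bu\cdot\nabla u_8&=-z\big(-\Delta\eta+\bV\cdot\nabla\eta-\eta^2\big)\\
&=-z\rho^{-4}\big(-h''-5\cot\theta\,h'+6h+bh'-2ah-h^2\big)=0.
\end{align*}
The remaining components of $\bu$ and $\nabla p$ vanish. This proves (1).

{\it Step 3. Integrability and energy.} In $B_R^+$ we have
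\begin{align}\label{size}
|\bV|\leq C\rho^{-1},\qquad |\nabla^k\bu|+|\nabla^kp|\leq C_R\,\rho^{-2-k},\quad k=0,1,2.
\end{align}
The function $\rho^{-s}$ is locally integrable for $s<7$, which gives the integrability stated in (2).

Let $\chi$ be smooth, with $0\leq\chi\leq 1$, $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. Set $\chi_\epsilon=\chi(\rho/\epsilon)$. The set $B_R^+\cap\{\epsilon<\rho<2\epsilon\}$ has measure $O(\epsilon^7)$. On this set \eqref{size} gives
\begin{align}\label{cut}
|\bu|^2\big(|\nabla\chi_\epsilon|^2+|\nabla\chi_\epsilon|+|\Delta\chi_\epsilon|\big)+(|\bu|^2+|p|)\,|\bu\cdot\nabla\chi_\epsilon|\leq C_R\,\epsilon^{-6}.
\end{align}
For the last term we used $\bu\cdot\nabla\chi_\epsilon=\bV\cdot\nabla\chi_\epsilon$. It follows that $\chi_\epsilon\bu\to\bu$ in $H^1(B_R^+)$. Each $\chi_\epsilon\bu$ is smooth up to the wall and vanishes there, so $\bu$ has zero trace.

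Now multiply the momentum equation by $2\phi\chi_\epsilon\bu$ and integrate by parts. No boundary term appears, and we obtain \eqref{lei} with equality for the test function $\phi\chi_\epsilon$. By \eqref{cut}, the terms containing derivatives of $\chi_\epsilon$ are $O(\epsilon)$. The other terms converge by dominated convergence. Hence $(\bu,p)$ is a suitable weak solution and (2) holds.

Finally, $|\bu|\geq a(0)/\rho$ on $\{\theta=0\}$ and $a(0)>0$. This proves (3).
\end{proof}

\section{The a priori analysis of the profile equations}\label{sec3}

\subsection{The fixed point formulation}

We write $\|\cdot\|$ for the norm of $C(I)$, and
\begin{align*}
\langle g\rangle=\int_0^{\pi/2}g(\theta)\sin^5\theta\,d\theta.
\end{align*}
Let $K\subset C(I)$ be the closed convex cone of nonnegative nonincreasing functions. It is closed under products, and $\langle g\rangle>0$ for every $g\in K\setminus\{0\}$. For $b\in C(I)$ put
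\begin{align*}
\omega(\theta)=\sin^5\theta\,\exp\Big(-\int_0^\theta b\Big),\qquad
L_b\varphi=-\frac{(\omega\varphi')'}{\omega}=-\varphi''-5\cot\theta\,\varphi'+b\varphi'.
\end{align*}

\begin{lemma}\label{linear}
For $b,g\in C(I)$, the problem
\begin{align}\label{lin}
(L_b+6)\varphi=g,\qquad \varphi'(0)=\varphi\Big(\frac\pi2\Big)=0,
\end{align}
has a unique solution $\varphi=G_bg$ in $C^1(I)\cap C^2((0,\frac\pi2])$. The operator $G_b$ is compact on $C(I)$ and depends continuously on $b$ in the operator norm. Moreover, $\|G_bg\|\leq\frac16\|g\|$ and $G_bK\subset K$.
\end{lemma}

\begin{proof}
For $0\leq s\leq\sigma\leq\frac\pi2$ we have $\omega(s)\leq e^{\pi\|b\|/2}\omega(\sigma)$. Hence
\begin{align*}
J_bg(\theta)=\int_\theta^{\pi/2}\frac1{\omega(\sigma)}\int_0^\sigma\omega(s)g(s)\,ds\,d\sigma
\end{align*}
defines a bounded operator from $C(I)$ to $C^1(I)$ which depends continuously on $b$. The problem \eqref{lin} is equivalent to $\varphi+6J_b\varphi=J_bg$. If $g=0$, multiplication of \eqref{lin} by $\omega\varphi$ gives $\varphi=0$. By the Fredholm alternative, $G_b=(1+6J_b)^{-1}J_b$ exists, is compact and is continuous in $b$.

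Multiplying \eqref{lin} by $\omega(\pm\varphi-\frac16\|g\|)_+$ gives the stated bound. Multiplying it by $\omega\varphi_-$ shows that $\varphi\geq0$ if $g\geq0$.

Let $g\in K$ and $W=\omega\varphi'$. Then $W(0)=0$, and $W(\frac\pi2)\leq0$ because $\varphi\geq0=\varphi(\frac\pi2)$. Suppose that $W$ is positive somewhere. Then $W>0$ on an interval $(\theta_1,\theta_2)$ with $W(\theta_1)=W(\theta_2)=0$. On this interval $W'=\omega(6\varphi-g)$, and $6\varphi-g$ is increasing. Since $W'$ is positive at points arbitrarily close to $\theta_1$, it is positive on the whole interval. This contradicts $W(\theta_2)=0$. Thus $\varphi\in K$.
\end{proof}

Let $\mathcal K=K\times K$, with norm $\|a\|+\|h\|$. For $(a,h)\in\mathcal K$ define
\begin{align}\label{defb}
b(\theta)=\frac1{\sin^5\theta}\int_0^\theta(h-5a)(s)\sin^5s\,ds.
\end{align}
Then $b\in C^1(I)$, $b(0)=0$, and the third equation in \eqref{ode} holds. Also $|b(\theta)|\leq\theta\|h-5a\|$ and $\|b'\|\leq6\|h-5a\|$. The condition $b(\frac\pi2)=0$ is equivalent to $\langle h\rangle=5\langle a\rangle$, and we use the constant $c$ to achieve it. Set
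\begin{align*}
\varphi_0=G_b1,\qquad\varphi_1=G_b(a^2),\qquad\mu=\tfrac15\langle h\rangle,
\end{align*}
and
\begin{align}\label{kc}
(\kappa,c)=
\begin{cases}
\big(1,\ (\mu-\langle\varphi_1\rangle)/\langle\varphi_0\rangle\big), &\text{if }\langle\varphi_1\rangle\leq\mu,\\
\big(\mu/\langle\varphi_1\rangle,\ 0\big), &\text{if }\langle\varphi_1\rangle>\mu.
\end{cases}
\end{align}
For a parameter $t\geq0$ we define
\begin{align*}
T_t(a,h)=\big(\kappa\varphi_1+c\varphi_0,\ G_b(h^2+2ah+t)\big).
\end{align*}
In both cases of \eqref{kc} we have $0\leq\kappa\leq1$, $c\geq0$ and
\begin{align}\label{mass}
\langle\kappa\varphi_1+c\varphi_0\rangle=\tfrac15\langle h\rangle.
\end{align}

By Lemma \ref{linear}, $T_t$ maps $\mathcal K$ into itself. The map $(t,a,h)\mapsto T_t(a,h)$ is continuous. Indeed, $\kappa$ can be discontinuous only where $\varphi_1=0$, and at such points $\kappa\varphi_1$ is continuous because $\|\kappa\varphi_1\|\leq\|\varphi_1\|$. On a bounded subset of $\mathcal K$, the function $b$ stays in a compact subset of $C(I)$, so $\langle\varphi_0\rangle$ has a positive lower bound. By Lemma \ref{linear} again, the map is completely continuous.

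\subsection{The sign of the polar velocity}

\begin{proposition}\label{sign}
Let $t\geq0$, and let $(a,h)\neq(0,0)$ be a fixed point of $T_t$ in $\mathcal K$. Then \eqref{bc} holds and
\begin{align}\label{odet}
(L_b+6)a=a^2+c,\qquad(L_b+6)h=h^2+2ah+t.
\end{align}
The functions $a$ and $h$ are positive on $[0,\frac\pi2)$, and
\begin{align}\label{bounds}
b\geq0,\qquad h(0)\geq5a(0),\qquad0<c\leq36,\qquad t\leq36.
\end{align}
\end{proposition}

\begin{proof}
By \eqref{mass}, $\langle h\rangle=5\langle a\rangle$. Hence $b(\frac\pi2)=0$, and neither $a$ nor $h$ vanishes identically. The other conditions in \eqref{bc} follow from \eqref{lin} and \eqref{defb}.

We have $(L_b+6)a=\kappa a^2+c$, as well as the second equation in \eqref{odet}. Multiply the former by $\omega h$ and the latter by $\omega a$, integrate and subtract. This gives
\begin{align*}
c\int_I\omega h\,d\theta=\int_I\omega\big((2-\kappa)a^2h+ah^2+ta\big)d\theta>0.
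\end{align*}
So $c>0$. By \eqref{kc}, $\kappa=1$, and \eqref{odet} follows.

If $a$ or $h$ had a zero in $[0,\frac\pi2)$, it would vanish on an interval ending at $\frac\pi2$. For $a$ this contradicts $c>0$. For $h$ it would force $t=0$, and then $h\equiv0$ by uniqueness for a linear homogeneous equation. Thus both functions are positive on $[0,\frac\pi2)$.

We claim that $Q=h/a$ is nonincreasing. Let
\begin{align*}
W=\omega(ah'-ha')=\omega a^2Q',\qquad m=c-a^2-ah.
\end{align*}
Then $W(0)=W(\frac\pi2)=0$, the function $m$ is nondecreasing, and \eqref{odet} yields
\begin{align*}
W'=\omega a\,(Qm-t).
\end{align*}
Suppose that $W>0$ on an interval $(\theta_1,\theta_2)$ with $W(\theta_1)=W(\theta_2)=0$. Then $Q$ is positive and increasing there. At some points arbitrarily close to $\theta_1$ we have $W'>0$, that is, $Qm>t\geq0$. At such a point $m>0$, so $Qm$ is nondecreasing from this point up to $\theta_2$. Hence $W'>0$ on $(\theta_1,\theta_2)$, which is impossible. This proves the claim.

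Consequently $h-5a=a(Q-5)$ can change sign only from positive to negative. Since $\langle h-5a\rangle=0$, we conclude that $Q(0)\geq5$ and that the integral in \eqref{defb} is nonnegative. This gives the first two inequalities in \eqref{bounds}.

Now $ba'\leq0$ and $bh'\leq0$. By \eqref{odet},
\begin{align*}
(L_0+6)a\geq a^2+c,\qquad(L_0+6)h\geq h^2+t,
\end{align*}
where $L_0$ denotes the operator with $b=0$. Two integrations by parts give $\langle\cos\theta\,L_0a\rangle=6\langle a\cos\theta\rangle$, and the same identity holds for $h$. Therefore
\begin{align*}
\big\langle\big((a-6)^2+c-36\big)\cos\theta\big\rangle\leq0,\qquad
\big\langle\big((h-6)^2+t-36\big)\cos\theta\big\rangle\leq0.
\end{align*}
Thus $c\leq36$ and $t\leq36$.
\end{proof}

\subsection{The existence of a Lyapunov function}

If $h$ concentrates at the pole, rescaling leads to the system
\begin{align}\label{limit}
\begin{cases}
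-A''-\frac5rA'+BA'=A^2,\\
-H''-\frac5rH'+BH'=H^2+2AH,\\
B(r)=r^{-5}\int_0^r(H-5A)(s)\,s^5\,ds,
\end{cases}\qquad r>0.
\end{align}
If $A$ and $B$ were absent, the second equation would have the positive solution $(1+r^2/24)^{-2}$. The coupled system has no such solution.

\begin{proposition}\label{liouville}
There are no nonnegative nonincreasing functions $A,H\in C^1([0,\infty))\cap C^2((0,\infty))$ which satisfy \eqref{limit} with $H(0)=1$ and $B\geq0$.
\end{proposition}

\begin{proof}
Suppose that such functions exist. By uniqueness for the second equation, viewed as a linear equation for $H$, we have $H>0$ everywhere.

Let $\varphi$ be either $A$ or $H$. Since $B\varphi'\leq0$, we have $-(r^5\varphi')'\geq r^5\varphi^2$. Integrating and using the monotonicity of $\varphi$, we obtain $-\varphi'\geq r\varphi^2/6$. Hence $(1/\varphi)'\geq r/6$ as long as $\varphi>0$, and
\begin{align}\label{decay}
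A(r)\leq\frac{12}{r^2},\qquad H(r)\leq\frac{12}{r^2}.
\end{align}

{\it Step 1. $A\equiv0$.} We use the usual cut-off argument for stable solutions; compare \cite{fa07}. Let $\Omega(r)=r^5\exp(-\int_0^rB)$, so that $0<\Omega\leq r^5$ for $r>0$. Then
\begin{align*}
-(\Omega A')'=\Omega A^2,\qquad-(\Omega H')'=\Omega(H+2A)H.
\end{align*}
Let $\psi$ be a Lipschitz function on $[0,\infty)$ with bounded support. Multiplying the second equation by $\psi^2/H$ gives
\begin{align*}
\int_0^\infty\Omega(H+2A)\psi^2dr=\int_0^\infty\Omega\Big(\frac{2\psi\psi'H'}{H}-\frac{\psi^2(H')^2}{H^2}\Big)dr\leq\int_0^\infty\Omega(\psi')^2dr.
\end{align*}
Take $\psi=A\zeta$, where $\zeta$ is Lipschitz with bounded support. Multiplying the first equation by $A\zeta^2$ shows that the right side equals $\int\Omega A^3\zeta^2+\int\Omega A^2(\zeta')^2$. Together with \eqref{decay}, this yields
\begin{align*}
\int_0^\infty\Omega A^3\zeta^2dr\leq\int_0^\infty\Omega A^2(\zeta')^2dr\leq144\int_0^\infty r(\zeta')^2dr.
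\end{align*}
For $R>1$, choose $\zeta=1$ on $[0,R]$, $\zeta=2-\log r/\log R$ on $[R,R^2]$, and $\zeta=0$ beyond $R^2$. The last integral is then $1/\log R$. Letting $R\to\infty$, we find $A\equiv0$.

{\it Step 2. The equation for $H$.} Put
\begin{align*}
\tau=\log r,\qquad y=r^2H,\qquad\beta=rB,
\end{align*}
and denote $d/d\tau$ by a dot. Since $A\equiv0$, the system \eqref{limit} becomes
\begin{align}\label{auto}
\ddot y=4y-y^2+\beta(\dot y-2y),\qquad\dot\beta=y-4\beta.
\end{align}
By \eqref{decay} and the formula for $B$, we have $0<y\leq12$ and $0<\beta\leq3$. Every interval of length one contains a point where $|\dot y|\leq12$, and $|\ddot y|\leq3|\dot y|+C$. By Gronwall's inequality $\dot y$ is bounded. Thus $(y,\dot y,\beta)$ is a bounded orbit of the autonomous system \eqref{auto}.

Define
\begin{align*}
\mathcal E=\frac12\dot y^2-2y^2+\frac13y^3+\beta y^2-\frac{16}3\beta^3.
\end{align*}
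Along any solution of \eqref{auto},
\begin{align}\label{lyap}
\dot{\mathcal E}=\beta\dot y^2+(y^2-16\beta^2)\dot\beta=\beta\dot y^2+(y-4\beta)^2(y+4\beta).
\end{align}
This is nonnegative on our orbit. As $\tau\to-\infty$, the orbit tends to the origin, and $\dot y=r^2(2H+rH')$ is positive for small $r$. Hence $\mathcal E$ increases from $0$ to a limit $\mathcal E_\infty>0$.

The set of limit points of the orbit as $\tau\to+\infty$ is nonempty and invariant. On this set $y\geq0$, $\beta\geq0$ and $\mathcal E=\mathcal E_\infty$. By \eqref{lyap}, every orbit in this set satisfies $y=4\beta$. Then $\dot\beta=0$, so $y$ is constant too, and $y(4-y-2\beta)=0$. Therefore
\begin{align*}
(y,\dot y,\beta)=(0,0,0)\qquad\text{or}\qquad(y,\dot y,\beta)=\Big(\frac83,0,\frac23\Big).
\end{align*}
At the first point $\mathcal E=0$. At the second,
\begin{align*}
\mathcal E=-\frac{128}9+\frac{512}{81}+\frac{128}{27}-\frac{128}{81}=-\frac{128}{27}.
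\end{align*}
Both values contradict $\mathcal E_\infty>0$.
\end{proof}

\subsection{The uniform bound for the profiles}

\begin{proposition}\label{uniform}
There is a constant $R_0>1$ such that, for every $t\geq0$, every fixed point of $T_t$ in $\mathcal K$ satisfies $\|a\|+\|h\|<R_0$.
\end{proposition}

\begin{proof}
By \eqref{bounds}, it suffices to bound $h(0)$. Suppose that $(a_j,h_j)$ are fixed points of $T_{t_j}$ with $\delta_j:=h_j(0)^{-1/2}\to0$. Let $b_j$ and $c_j$ be the corresponding quantities in \eqref{defb} and \eqref{kc}. For $0\leq r\leq\pi/(2\delta_j)$ set
\begin{align*}
&A_j(r)=\delta_j^2a_j(\delta_jr),\qquad H_j(r)=\delta_j^2h_j(\delta_jr),\qquad B_j(r)=\delta_jb_j(\delta_jr),\\
&S_j(r)=\delta_j^{-1}\sin(\delta_jr),\qquad\Omega_j(r)=S_j^5(r)\exp\Big(-\int_0^rB_j\Big).
\end{align*}
The functions $A_j$ and $H_j$ are nonincreasing, with $0\leq A_j\leq\frac15$ and $0\leq H_j\leq H_j(0)=1$. By \eqref{defb} and \eqref{odet},
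\begin{align}\label{scaled}
\begin{cases}
-\Omega_jA_j'(r)=\int_0^r\Omega_j\big(A_j^2-6\delta_j^2A_j+\delta_j^4c_j\big)ds,\\
-\Omega_jH_j'(r)=\int_0^r\Omega_j\big(H_j^2+2A_jH_j-6\delta_j^2H_j+\delta_j^4t_j\big)ds,\\
S_j^5B_j(r)=\int_0^rS_j^5\,(H_j-5A_j)\,ds.
\end{cases}
\end{align}
The last equation and \eqref{bounds} give $0\leq B_j\leq r$. Hence $\Omega_j(s)\leq e^{r^2/2}\Omega_j(r)$ for $s\leq r$. Since $c_j,t_j\leq36$, the first two equations imply
\begin{align*}
|A_j'(r)|+|H_j'(r)|\leq Cre^{r^2/2},
\end{align*}
with $C$ independent of $j$.

Along a subsequence, $A_j$ and $H_j$ converge locally uniformly on $[0,\infty)$ to functions $A$ and $H$. By \eqref{scaled}, the sequences $B_j$, $A_j'$ and $H_j'$ converge locally uniformly as well. The limits solve \eqref{limit}. They are such that $A$ and $H$ are nonnegative and nonincreasing, $H(0)=1$ and $B\geq0$. This contradicts Proposition \ref{liouville}.
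\end{proof}

\section{The existence of a nontrivial profile}\label{sec4}

For $R>0$ let $\mathcal K_R=\{(a,h)\in\mathcal K:\|a\|+\|h\|<R\}$. We use the fixed point index $i(T,\mathcal K_R)$ relative to the cone $\mathcal K$; see \cite[Section 11]{am76}. It is an integer, defined for every completely continuous map $T:\overline{\mathcal K_R}\to\mathcal K$ without fixed points of norm $R$. It equals $1$ for the zero map, and it equals $0$ if $T$ has no fixed point. It is invariant under completely continuous homotopies without fixed points of norm $R$. Finally, if $R_1<R_2$ and the indices on $\mathcal K_{R_1}$ and $\mathcal K_{R_2}$ are defined and different, then $T$ has a fixed point whose norm lies in $(R_1,R_2)$.

\begin{proof}[Proof of Theorem \ref{profile}]
Suppose that $(a,h)=\lambda T_0(a,h)$, with $0\leq\lambda\leq1$ and $\|a\|+\|h\|=1$. By Lemma \ref{linear},
\begin{align*}
\|h\|\leq\frac16\big(\|h\|+2\|a\|\big)\|h\|\leq\frac13\|h\|,
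\end{align*}
so $h=0$. Then \eqref{mass} gives $\langle a\rangle=0$, and so $a=0$. This contradicts $\|a\|+\|h\|=1$. Thus $\lambda T_0$ is an admissible homotopy, and
\begin{align*}
i(T_0,\mathcal K_1)=1.
\end{align*}

By Proposition \ref{uniform}, the maps $T_t$ with $0\leq t\leq37$ form an admissible homotopy on $\mathcal K_{R_0}$. The map $T_{37}$ has no nonzero fixed point, by \eqref{bounds}. It does not fix $(0,0)$ either, since $G_b1\neq0$. Hence
\begin{align*}
i(T_0,\mathcal K_{R_0})=i(T_{37},\mathcal K_{R_0})=0.
\end{align*}

Therefore $T_0$ has a fixed point $(a,h)\in\mathcal K$ with $1<\|a\|+\|h\|<R_0$. Define $b$ and $c$ by \eqref{defb} and \eqref{kc}. By Proposition \ref{sign} with $t=0$, they solve \eqref{ode} and \eqref{bc}, and they have all the properties stated in Theorem \ref{profile}. This also completes the proof of Theorem \ref{main}.
\end{proof}

\begin{thebibliography}{99}

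\bibitem{am76} H. Amann. {\it Fixed point equations and nonlinear eigenvalue problems in ordered Banach spaces.} SIAM Rev. 18 (1976), 620--709.

\bibitem{bglwx} J. Bang, C. Gui, H. Liu, Y. Wang and C. Xie. {\it Rigidity of steady solutions to the Navier--Stokes equations in high dimensions and its applications.} arXiv:2306.05184.

\bibitem{fln82} D. G. de Figueiredo, P.-L. Lions and R. D. Nussbaum. {\it A priori estimates and existence of positive solutions of semilinear elliptic equations.} J. Math. Pures Appl. 61 (1982), 41--63.

\bibitem{dg14} H. Dong and X. Gu. {\it Boundary partial regularity for the high dimensional Navier--Stokes equations.} J. Funct. Anal. 267 (2014), 2606--2637.

\bibitem{ds12} H. Dong and R. M. Strain. {\it On partial regularity of steady-state solutions to the 6D Navier--Stokes equations.} Indiana Univ. Math. J. 61 (2012), 2211--2229.

\bibitem{fa07} A. Farina. {\it On the classification of solutions of the Lane--Emden equation on unbounded domains of $\R^N$.} J. Math. Pures Appl. 87 (2007), 537--561.

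\bibitem{fr94} J. Frehse and M. R\r{u}\v{z}i\v{c}ka. {\it Regularity for the stationary Navier--Stokes equations in bounded domains.} Arch. Ration. Mech. Anal. 128 (1994), 361--380.

\bibitem{fr96} J. Frehse and M. R\r{u}\v{z}i\v{c}ka. {\it Existence of regular solutions to the steady Navier--Stokes equations in bounded six-dimensional domains.} Ann. Scuola Norm. Sup. Pisa Cl. Sci. 23 (1996), 701--719.

\bibitem{ge79} C. Gerhardt. {\it Stationary solutions to the Navier--Stokes equations in dimension four.} Math. Z. 165 (1979), 193--197.

\bibitem{gs81} B. Gidas and J. Spruck. {\it A priori bounds for positive solutions of nonlinear elliptic equations.} Comm. Partial Differential Equations 6 (1981), 883--901.

\bibitem{glwx26} C. Gui, H. Liu, Y. Wang and C. Xie. {\it Self-similar solutions to the steady Navier--Stokes equations in arbitrarily high dimensions.} arXiv:2610.09840.

\bibitem{ha17} G. Hamel. {\it Spiralf\"ormige Bewegungen z\"aher Fl\"ussigkeiten.} Jahresber. Deutsch. Math.-Verein. 25 (1917), 34--60.

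\bibitem{je15} G. B. Jeffery. {\it The two-dimensional steady motion of a viscous fluid.} Philos. Mag. 29 (1915), 455--465.

\bibitem{ka04} K. Kang. {\it On regularity of stationary Stokes and Navier--Stokes equations near boundary.} J. Math. Fluid Mech. 6 (2004), 78--101.

\bibitem{kmt18} K. Kang, H. Miura and T.-P. Tsai. {\it Green tensor of the Stokes system and asymptotics of stationary Navier--Stokes flows in the half space.} Adv. Math. 323 (2018), 326--366.

\bibitem{la44} L. Landau. {\it A new exact solution of Navier--Stokes equations.} C. R. (Doklady) Acad. Sci. URSS 43 (1944), 286--288.

\bibitem{lly18} L. Li, Y. Y. Li and X. Yan. {\it Homogeneous solutions of stationary Navier--Stokes equations with isolated singularities on the unit sphere. I. One singularity.} Arch. Ration. Mech. Anal. 227 (2018), 1091--1163.

\bibitem{ly22} Y. Y. Li and Z. Yang. {\it Regular solutions of the stationary Navier--Stokes equations on high dimensional Euclidean space.} Comm. Math. Phys. 394 (2022), 711--734.

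\bibitem{li58} C. C. Lin. {\it Note on a class of exact solutions in magneto-hydrodynamics.} Arch. Ration. Mech. Anal. 1 (1958), 391--395.

\bibitem{lw18} J. Liu and W. Wang. {\it Boundary regularity criteria for the 6D steady Navier--Stokes and MHD equations.} J. Differential Equations 264 (2018), 2351--2376.

\bibitem{lu19} X. Luo. {\it Stationary solutions and nonuniqueness of weak solutions for the Navier--Stokes equations in high dimensions.} Arch. Ration. Mech. Anal. 233 (2019), 701--747.

\bibitem{sdh01} S. R. Stow, P. W. Duck and R. E. Hewitt. {\it Three-dimensional extensions to Jeffery--Hamel flow.} Fluid Dynam. Res. 29 (2001), 25--46.

\bibitem{st88} M. Struwe. {\it On partial regularity results for the Navier--Stokes equations.} Comm. Pure Appl. Math. 41 (1988), 437--458.

\bibitem{st95} M. Struwe. {\it Regular solutions of the stationary Navier--Stokes equations on $\R^5$.} Math. Ann. 302 (1995), 719--741.

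\bibitem{sv11} V. \v{S}ver\'ak. {\it On Landau's solutions of the Navier--Stokes equations.} J. Math. Sci. (N.Y.) 179 (2011), 208--228.

\bibitem{tx98} G. Tian and Z. Xin. {\it One-point singular solutions to the Navier--Stokes equations.} Topol. Methods Nonlinear Anal. 11 (1998), 135--145.

\bibitem{wy26} W. Wang and G. Yang. {\it Regular solutions of the stationary Navier--Stokes equations in arbitrarily high dimensions.} arXiv:2609.24206.

\bibitem{wxz26} Y. Wang, C. Xie and S. Zhang. {\it Self-similar stationary Navier--Stokes flows in a half-space with arbitrarily large swirl forcing.} arXiv:2608.25432.

\end{thebibliography}
\end{document}
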